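\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb R H^n}
\newcommand{\OO}{\mathcal O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Closed hyperbolic manifolds with prescribed trace field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hyperbolic geometry, non-arithmetic lattices, trace fields, hyperplane arrangements.}

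\begin{abstract}
We show that for every $n\ge 4$, each real number field with at least two real places is the adjoint trace field of a closed hyperbolic $n$-manifold. This follows from our main result: if $q$ is an anisotropic quadratic form of signature $(n,1)$ over a real number field $K$, then $\SO(q,\OO_K)$ contains a cocompact lattice of $\SO(n,1)$, with no further condition on $q$ at the other places of $K$. As a consequence, in every dimension $n\ge 4$ there are cocompact lattices without subarithmetic subgroups.
\end{abstract}

\maketitle

\section{Introduction}

A lattice $\Lambda\subset\PO(n,1)$ with $n\ge4$ comes with a number field
\[
k(\Lambda)=\QQ(\tr\Ad\gamma : \gamma\in\Lambda)\subset\RR,
\]
its \emph{trace field}, and with an algebraic group over that field, its \emph{ambient group}. Both are commensurability invariants \cite{Vi71}. If $\Lambda$ is arithmetic, then the field is totally real and the group is compact at all archimedean places but one.

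Non-arithmetic lattices in these dimensions have come from reflection groups \cite{Vi67}, which exist only in bounded dimension, and from gluing pieces of arithmetic quotients \cite{GPS,BT}. Gluings also arise in real algebraic geometry. Allcock, Carlson and Toledo found one in the moduli space of stable real cubic surfaces \cite{ACT}. De Gaay Fortman showed that the three arithmetic pieces of the moduli space of real binary quintics assemble to the triangle orbifold of type $(3,5,10)$, and derived from this a non-arithmetic lattice in every dimension \cite{dGF1,dGF2}.

One would like to know whether all lattices stay this close to arithmetic ones. Gromov and Piatetski-Shapiro call a discrete group \emph{subarithmetic} if it is Zariski dense and virtually contained in an arithmetic lattice. They asked whether every lattice in $\PO(n,1)$, perhaps for large $n$, contains such a subgroup \cite[Question 0.4]{GPS}. Emery and Mila proved that gluing arithmetic pieces along totally geodesic hypersurfaces only adjoins square roots to the trace field. They asked whether every lattice with $n\ge4$ is \emph{pseudo-arithmetic} and, more weakly, whether its trace field is totally real \cite[Questions 1.8 and 1.10]{EM}. Kolpakov recently gave three non-cocompact reflection groups in dimension four whose trace fields are not \cite{Ko}.

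Low dimensions suggest a different picture. Every real number field is the trace field of a closed hyperbolic surface, see \cite{Je}, and Neumann conjectured an analogous realization statement for three-manifolds \cite{Ne}. It turns out that much of this freedom persists in all dimensions.

\begin{theorem}\label{th:field}
Let $n\ge4$, and let $K\subset\RR$ be a number field with at least two real places. Then $K$ is the trace field of a closed orientable hyperbolic $n$-manifold whose adjoint traces are algebraic integers. In particular, every real algebraic number lies in the trace field of a closed hyperbolic $n$-manifold.
\end{theorem}

Our main result also prescribes the ambient group and finitely many totally geodesic hypersurfaces. For a vector $e$ with $q(e)>0$, let $H_e\subset\HH$ be the hyperplane orthogonal to $e$.

\begin{theorem}\label{th:main}
Let $n\ge 4$, let $K\subset\RR$ be a number field, and let $q$ be an anisotropic quadratic form on $K^{n+1}$ that has signature $(n,1)$ over $\RR$. Let $e_1,\dots,e_u\in K^{n+1}$ with $q(e_j)>0$. Then every finite index subgroup of $\SO(q,\OO_K)$ contains a torsion-free subgroup $\Lambda$ such that:
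\begin{enumerate}
\item $\Lambda$ is a cocompact lattice in $\SO(q,\RR)\cong\SO(n,1)$;
\item the stabilizer of $H_{e_j}$ in $\Lambda$ acts cocompactly on $H_{e_j}$, for each $j$;
\item the trace field of $\Lambda$ is $K$, and its ambient group is the adjoint group of $\SO(q)$.
\end{enumerate}
\end{theorem}

The field $K$ may have complex places, and $q$ may be indefinite at several real places. In these cases $\SO(q,\OO_K)$ is not discrete in $\SO(n,1)$. Choosing $K$ suitably, we answer the question of Gromov and Piatetski-Shapiro.

\begin{theorem}\label{th:subarithmetic}
For every $n\ge4$, there is a cocompact lattice in $\PO(n,1)$ that contains no subarithmetic subgroup. It can be chosen so that its trace field is neither totally real nor solvable by radicals.
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item The two questions of Emery and Mila thus have a negative answer for closed manifolds in every dimension $n\ge4$.
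\item Every $\vartheta\in(0,\pi)$ with algebraic cosine is the angle between two closed immersed totally geodesic hypersurfaces of a closed hyperbolic $n$-manifold. To see this, choose a prime $l$ with $\sqrt l\notin\QQ(\cos\vartheta)$, and apply Theorem \ref{th:main} to the form $-\sqrt l\,x_0^2+2\cos\vartheta\,x_1x_2+x_1^2+\dots+x_n^2$.
\item We do not realize fields with exactly one real place. Over such a field every form of signature $(n,1)$ with $n\geq 4$ is isotropic, and our proof needs anisotropy. The proof gives no bound on volumes.
\item The proof starts from a cut-and-project arrangement of hyperplanes (see \cite{BHP} for such constructions), which has an invariant measure but in general no symmetry. We make it periodic along lines, then along planes, and so on. The gluing equations, and the scheme in which a wall remembers the walls of lower colour that cross it, are taken from Agol \cite{Ag}, and rest on the work of Wise \cite{Wi}. Closed objects were built from invariant measures by Bowen \cite{Bo} for graphs and by Kahn and Markovic \cite{KM} for surfaces. We also use locally consistent distributions in the spirit of Sherali and Adams \cite{SA}, and Hoeffding's decomposition \cite{Ho}. The new ingredient is Proposition \ref{prop:level}. It says that once one family of subspaces has been made periodic, enough independence can be restored to treat the next family.
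\end{enumerate}
\end{remarks}

\subsection{Overview of this paper}
Section \ref{sec:arr} constructs the arrangement and describes the decorations that its subspaces will carry. In Section \ref{sec:laws} we define the class of random decorated arrangements that serves as our induction hypothesis. In Section \ref{sec:level} we prove that this class is stable under adding periodic decorations. In Section \ref{sec:periodic} we construct such decorations by gluing, and complete the induction. Theorems \ref{th:field}, \ref{th:main} and \ref{th:subarithmetic} are proved in Section \ref{sec:final}.

\section{Notation}

Fix $n$, $K$, $q$ and $e_1,\dots,e_u$ as in Theorem \ref{th:main}. After scaling, $e_j\in\OO_K^{n+1}$. We have $K\neq\QQ$ by Meyer's theorem. Let $G=\SO(q,\RR)^\circ$, and put
\[
X=\prod_v\SO(q,K_v)^\circ,\qquad V'=\bigoplus_v K_v^{n+1},
\]
where $v$ runs through the archimedean places other than the given one. As $q$ is anisotropic, $\SO(q,\OO_K)\cap(G\times X)$ is a cocompact lattice in $G\times X$ \cite{BHC}.

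Points of $X$ are called \emph{positions}. We give $X$ a left-invariant Riemannian metric and put $d=\dim X$. We identify a neighbourhood of $x\in X$ with an open subset of $\operatorname{Lie}X\cong\RR^d$ by $\xi\mapsto x\exp\xi$. Convexity in $X$ refers to these charts, and will only be used at scales tending to zero. We write $C^{+t}$ for the $t$-neighbourhood of a set $C$, and call $z$ \emph{$t$-deep} in $C$ if $B(z,t)\subset C$.

\section{Preliminaries on decorated hyperplane arrangements}\label{sec:arr}

\subsection{The arrangement}
For a function $f\colon V'\to\RR$ and $e\in K^{n+1}$, put $f_e(x)=f(x^{-1}e)$.

\begin{lemma}\label{lem:arr}
Any finite index subgroup of $\SO(q,\OO_K)$ has a torsion-free subgroup $\Gamma\subset G\times X$ of finite index for which the following holds. There is a finite union $\mathcal E\subset\OO_K^{n+1}$ of $\Gamma$-orbits of positive vectors, containing $e_1,\dots,e_u$, and a smooth proper function $f\colon V'\to\RR$, bounded below, such that $f_{e_j}(1)<0$ for all $j$ and, for all $x\in X$:
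\begin{enumerate}
\item every open geodesic segment of length one is crossed transversally by some $H_e$ with $e\in\mathcal E$ and $f_e(x)<-1$;
\item the number of $e\in\mathcal E$ such that $f_e(x)\le3$ and $H_e$ meets a given ball is bounded in terms of its radius;
\item the differentials at $x$ of the functions $f_e$ with $e \in \mathcal E$ and $f_e(x)\in\{0,1\}$ are linearly independent;
\item if $e\ne e'$ in $\mathcal E$ lie in one orbit and $f_e(x),f_{e'}(x)\le3$, then $\dist(H_e,H_{e'})>2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any torsion-free $\Gamma$. The space of pairs of a unit segment and a position is compact modulo $\Gamma$, and $K$-rational hyperplanes are dense. So (1) holds for finitely many orbits, provided that $f<-2$ on a large ball. For (2), we may move the centre of the ball and $x$ into a fixed compact set. Then $e$ is bounded at all archimedean places.

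For distinct vectors $e$, the points $x^{-1}e\in V'$ are distinct, so the values of $f$ at finitely many of them can be varied independently. By parametric transversality and Baire's theorem, a small perturbation of $f$ satisfies (3).

If $e,e'$ violate (4), then their inner product is bounded at every archimedean place, so $q(e-e')$ lies in a fixed finite subset of $\OO_K$. Replace $\Gamma$ by a deep congruence subgroup, keeping $\mathcal E$ and $f$. Then $q(e-e')=0$, and hence $e=e'$.
\end{proof}

We call the $\Gamma$-orbits in $\mathcal E$ \emph{colours}, and number them $1,2,\dots$.

\subsection{Sites, entries and patterns}
A \emph{level} is a pair $(\lambda,r)$, where $\lambda$ is a $k$-tuple of distinct colours, $1\le k\le n$, and $r\ge2$. A \emph{site} $s$ of this level is a $k$-tuple of vectors with colours $\lambda$ whose hyperplanes meet in a subspace $F_s\subset\HH$ of codimension $k$. We work with a finite ordered list of levels, preceded by a \emph{level zero} whose sites are the vectors $e\in\mathcal E$, with $F_e=H_e$. Metric statements about sites refer to the subspaces $F_s$.

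An \emph{entry} is a site together with a value. At level zero, the values are \emph{present} and \emph{absent}. A site \emph{exists} in a set of entries if it has level zero, or if all of its vectors are present in that set. An entry at a site $s$ of level $(\lambda,r)$ \emph{records} a set of entries of lower level in which $s$ exists. This set has exactly one entry at each site of lower level that exists in it and lies within distance $r$ of $s$, and no other entries. A value may contain further information.

We always assume that $\Gamma$ acts on entries, compatibly with these data, that there are finitely many orbits of entries of positive level, and that the stabilizer of such an entry acts cocompactly on $F_s$.

A \emph{configuration} on $U\subset\HH$ is a set with exactly one entry at each site that meets $U$ and exists in it, which contains every entry meeting $U$ that one of its members records. A \emph{pattern} is a set of entries, at most one per site, that is closed under recording. Unions and intersections of patterns are those of sets. Chains of recordings define a partial order on a pattern. We write $\gen a$ for the pattern generated by an entry $a$. A pattern is \emph{generated in $U$} if it is generated by entries that meet $U$.

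Patterns are used locally. We fix $(p,x)\in\HH\times X$, ignore all sites that miss some very large ball around $p$, and only consider patterns whose present vectors satisfy $f_e(x)\le3$. For entries near $p$, the proof of the next lemma shows that order and compatibility do not depend on the very large ball.

\begin{lemma}\label{lem:amalg}
For each $L$ there is $\kappa(L)\ge L$, depending only on $L$ and the levels, such that the following holds for patterns $P,P'$ generated in $B(p,L)$.
\begin{enumerate}
\item If $P\cup P'$ is a pattern, then $P\cap P'$ is generated in $B(p,\kappa(L))$.
\item Let $\gen a$ be a pattern, where $a$ meets $B(p,L)$ and $P$ has no entry at the site of $a$. Let $Q$ be generated by the entries recorded by $a$ that meet some set containing $B(p,\kappa(L))$. If $P\cup Q$ is a pattern, then so is $P\cup\gen a$, and $P\cap\gen a\subset Q$.
\end{enumerate}
\end{lemma}

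\begin{proof}
Call two sites \emph{close} if they are equal, or if they have different levels and lie within the recording distance of the higher one. In a pattern, entries at close sites are equal or one records the other. By Lemma \ref{lem:arr}(4), sites that are not close and not both of level zero have distance greater than two.

Let $a,b$ meet $B(p,L)$, and let $a'\in\gen a$ and $b'\in\gen b$ have the same site. Choose chains of recordings $a=a_0>\dots>a_k$ and $b=b_0>\dots>b_l$ such that $a_k\ge a'$, $b_l\ge b'$, and $a_k$ is close to $b_l$, with $k+l$ minimal. In the sequence $a_0,\dots,a_k,b_l,\dots,b_0$, consecutive terms are close. By minimality, non-consecutive terms have distance greater than two.

We claim that all terms meet a ball $B(p,\kappa(L))$. If not, then since the length of the sequence is bounded, we find radii $L\le c_1\ll c_2$ such that each term meets $B(p,c_1)$ or misses $B(p,c_2)$, and some term misses it. Take a maximal run of terms that miss $B(p,c_2)$. A bounded neighbourhood of their union has visual diameter $O(e^{-c_2})$ from $p$. The two terms adjacent to the run contain geodesics from $B(p,c_1)$ into this neighbourhood. For $c_2$ large in terms of $c_1$, these geodesics come within distance one of each other, which is a contradiction.

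In case (1), take $a'=b'$ in $P\cap P'$. The lower of $a_k$ and $b_l$ lies in $P\cap P'$, is at least $a'$, and meets $B(p,\kappa(L))$.

In case (2), let $b$ be a generator of $P$. If $k=0$, then $b_l$ has lower level than $a$, because $P$ has no entry at the site of $a$. So $b_l\in Q$. If $k>0$, then $a_k\in Q$, so $a_k$ and $b_l$ are comparable in $P\cup Q$. Thus in all cases $b'\in Q$ or $a'\in P\cap Q$. Either alternative gives $a'=b'\in Q$.
\end{proof}

\section{Local laws}\label{sec:laws}

In this section, we formulate the induction hypothesis and verify it for the undecorated arrangement.

\subsection{Good sequences}
A \emph{local law of radius $R$} assigns to each ball $U\subset\HH$ of radius at most $R$ a $\sigma$-finite measure on pairs $(\omega,\varphi)$. Here $\omega$ is a configuration on $U$, and $\varphi\colon U\to X$ is a map, called the \emph{field}. These measures must be $\Gamma$-equivariant and compatible with restriction. They need not come from a measure on configurations on all of $\HH$. For a pattern $P$, let $\mu_P^p$ be the distribution of $\varphi(p)$ on the event that $\omega$ contains the generators of $P$, and let $S^p(P)\subset X$ be its support.

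Consider a fixed list of levels and, for each large integer $i$, a collection of entries, a local law of radius tending to infinity, and a \emph{scale} $\eta_i\to0$. From now on, \emph{distances and volumes in $X$ are measured in units of $\eta_i$.} Given $L\ge2$ and $(p,x)$, we use the following terms for patterns generated in $B(p,L)$.
\begin{itemize}
\item A pattern $P$ \emph{occurs} if $S^p(P)$ meets $B(x,L)$.
\item An entry $a$ is \emph{clean over} a pattern $D\subset\gen a$ if
\[
S^{p'}(E\cup\gen a)\cap B(x,L)=S^{p'}(E)\cap B(x,L)
\]
for all $p'\in B(p,L)$ and all $E$ such that $E\cup\gen a$ is a pattern and $E\cap\gen a=D$.
\end{itemize}

\begin{definition}
The sequence is \emph{good} if the following holds as $i\to\infty$.
\begin{enumerate}
\item[(G1)] The oscillation of $\varphi$ is $o(1)$. Present vectors satisfy $f_e(\varphi)\le1+o(1)$, and absent vectors satisfy $f_e(\varphi)\ge-o(1)$.
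\end{enumerate}
Moreover, for each $L$ there is $\alpha>0$ such that the following holds, uniformly in $(p,x)$ and in patterns generated in $B(p,L)$.
\begin{enumerate}
\item[(G2)] If $P$ occurs, there is a number $m(P)>0$ and a closed convex set $C(P)$, with $\vol(C(P)\cap B(z,1))\ge\alpha$ for all $z\in C(P)$, such that the following holds in $B(x,2L)$. Each of $S^p(P)$ and $C(P)$ lies within $o(1)$ of the other, and $\mu^p_P/m(P)$ differs from Lebesgue measure on $C(P)$ by $o(1)$ on $1$-Lipschitz functions supported in this ball.
\item[(G3)] If $P\cup P'$ is a pattern that occurs, then
\[
m(P\cup P')\,m(P\cap P')=(1+o(1))\,m(P)\,m(P').
\]
\item[(G4)] Let $D$ occur and let $s$ be a site that meets $B(p,L)$. Then $\sum m(\gen a)=o(m(D))$, where the sum is over the entries $a$ at $s$ such that $\gen a$ occurs, $D\subset\gen a$, and $a$ is not clean over $D$.
\end{enumerate}
\end{definition}

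Thus, given a pattern, the position is nearly uniform on a convex set. Patterns are nearly independent over their intersection, and a typical new entry does not constrain the position.

We write $m(a)=m(\gen a)$. Up to the stated errors, $m(P)$ and $C(P)$ are unaffected by bounded changes of $p$, $x$ and $L$. By a diagonal argument, a good sequence remains good for some scale $\eta_i'=o(\eta_i)$.

A vector with $f_e(x)>3/2$ is absent whenever the position is near $x$. We call such an absent entry \emph{idle}, and we delete idle entries from patterns at will. By Lemma \ref{lem:arr}(2), the number of sites that then remain in a ball of radius $L$ is at most a constant $\nu(L)$.

\begin{lemma}\label{lem:start}
There is a good sequence with level zero only, in which $e_1,\dots,e_u$ are all present with positive measure.
\end{lemma}

\begin{proof}
Let $\varepsilon=1/i$ and $\eta_i=1/i^2$. Let the field be constant, with value $x$ distributed according to Haar measure. Given $x$, let the vectors $e$ be present independently: with probability $1$ if $f_e(x)\le0$, with probability $0$ if $f_e(x)\ge1$, and with probability $1-\varepsilon-(1-2\varepsilon)f_e(x)$ otherwise.

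The density of $\mu_P^p$ is a product with one factor for each entry. This factor is positive on $\{f_e<1\}$ for a present vector, and on $\{f_e>0\}$ for an absent one. Where it is positive, it is constant on $B(x,2L)$ up to a factor $1+o(1)$. By Lemma \ref{lem:arr}(3) and cocompactness, those boundaries of these sets that meet $B(x,2L)$ have uniformly independent normals. This gives (G2) and (G3). An entry can only fail to be clean if its boundary meets the ball, and then its factor is $O(\varepsilon)$. This gives (G4).
\end{proof}

\subsection{Regular patterns}
Fix a good sequence. A pattern $P\supset D$ is \emph{$L$-regular over $D$} at $(p,x)$ if the following holds: for every pattern $E$ generated in $B(p,L)$ with $D\subset E\subset P$, each $b\in P$ that meets $B(p,L)$ is clean over $E\cap\gen b$. Adding entries one at a time, we see that all such $E$ then have the same supports as $D$ in $B(x,L)$. Moreover, $\gen b$ is $L$-regular over $E\cap\gen b$.

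\begin{lemma}\label{lem:regular}
Fix $L$, and let $D$ occur. The sum of $m(P)$ over the occurring patterns $P\supset D$ that are generated in $B(p,L)$ and are not $L$-regular over $D$ is $o(m(D))$.
\end{lemma}

\begin{proof}
A configuration contains boundedly many patterns generated in $B(p,L)$. So (G2) gives $\sum_{P\supset E}m(P)=O(m(E))$ for every occurring $E$. Together with (G3), this bounds our sum by a constant times
\[
\sum_{E\supset D}\ \sum_{b\text{ not clean over }E\cap\gen b}m(E)\,\frac{m(b)}{m(E\cap\gen b)} .
\]
Given $E$, there are boundedly many choices for the site of $b$ and, by Lemma \ref{lem:amalg}(1), for $E\cap\gen b$. So the inner sum is $o(m(E))$ by (G4).
\end{proof}

\section{Adding a level}\label{sec:level}

\subsection{Models}
A good sequence \emph{extends} a good sequence $\mathscr S$ if it has further levels on top, a scale at most that of $\mathscr S$, and the following property. On each ball of its radius, its law can be coupled with that of $\mathscr S$ so that the entries at the old levels agree and the two fields have distance $O(1)$, in the units of $\mathscr S$.

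\begin{definition}
Let $\mathscr S$ be a good sequence and $\lambda$ a tuple of colours. A \emph{system of models} for $\lambda$ consists of the following, for each large $i$.
\begin{enumerate}
\item A local law on pairs $(\omega,y)$, of radius tending to infinity. On each ball, it can be coupled with the law of $(\omega,\varphi)$ in $\mathscr S$ so that the configurations agree and $\dist(y,\varphi)=o(1)$.
\item A $\Gamma$-set of \emph{models} $N$, with finitely many orbits. Each model is attached to a site $s$ with colours $\lambda$, and its stabilizer acts cocompactly on $F_s$.
\item For each ball $U$ within the radius that meets $F_s$, a decomposition of the law in (1), restricted to the event that $s$ exists, as a sum of measures indexed by the models at $s$. These measures are equivariant and compatible with restriction. Under each of them, $\omega$ is deterministic and $y$ is deterministic up to $o(1)$.
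\end{enumerate}
\end{definition}

The goal of this section is the following result.

\begin{proposition}\label{prop:level}
Suppose that $\mathscr S$ has a system of models for $\lambda$, and let $r\ge2$. Then $\mathscr S$ extends to a good sequence with one more level $(\lambda,r)$. Each new entry determines a model, and near this entry the new field lies within $O(1)$ of the field $y$ of that model, in the units of $\mathscr S$.
\end{proposition}

A model determines the position very precisely, so models at different sites are strongly correlated. We first replace $y$ by a field that reveals less about the model. We then make the models nearly independent given this field, while keeping all marginals exact.

\subsection{The parameters}\label{sec:param}
We fix $R$ and construct the new local law with radius $R$. At the end, $R$ will tend to infinity.

The \emph{type} of a finite set of sites counts its members on each level, including the new one. We order types lexicographically, with the highest level first. This is a well-order, and replacing a site by any number of sites of lower level lowers the type.

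Call a pattern \emph{old} if it has no new entry, and \emph{elementary} if it is old or generated by one new entry. If $P$ is not elementary, then it has at least two maximal entries, and one of them is new and has distance greater than two from the others. So we can choose a point $p_P$, depending equivariantly on the maximal sites of $P$ only, and a function $\rho\mapsto\rho^+$, with the following property: whenever $B(p,\rho)$ meets all maximal sites of $P$, we have
\[
B(p,\kappa(\rho))\subset B(p_P,\rho^+).
\]

Start with the pair consisting of $R$ and the largest type of size at most $\nu(R)$. From a pair $(\rho,\tau)$, pass to $\rho^+$ and the largest type smaller than $\tau$ of size at most $\nu(\rho^+)$. After finitely many steps we reach the zero type. Number the pairs backwards as $(R_t,\tau_t)$, for $0\le t\le t_*$, so that $R_{t_*}=R$ and $\tau_0=0$. A set of sites is \emph{$t$-admissible} if its type is at most $\tau_t$ and its members meet a common ball of radius $R_t$.

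Put $W=2R_0+10$ and $T=\kappa(R_0)+10W$, which we may assume to be an integer. We now choose, in this order,
\[
\theta>0\text{ small},\qquad\sigma>0\text{ small},\qquad\ell\in\mathbb N\text{ large},\qquad i\text{ large},
\]
and put $L_0=10(T+\ell)$. In the rest of this section, $o(1)$ denotes a quantity that can be made arbitrarily small by these choices. Constants in $O(\cdot)$ do not depend on them. All auxiliary choices are made measurably and equivariantly, which is possible because $\Gamma$ acts freely and properly on $\HH\times X$.

\subsection{Resampling the position}

\begin{lemma}\label{lem:transport}
For convex bodies $A\subset B(0,4)\subset\RR^d$ that contain a ball of radius $\theta$, there are maps $\Psi_A\colon[0,1]^d\to A$ that send Lebesgue measure to the uniform distribution on $A$, such that $\Psi_A(w)$ is uniformly continuous in $(A,w)$.
\end{lemma}

\begin{proof}
Let $\rho_A$ be the radial function of $A$ about its centroid $b_A$. Fix a continuous measure-preserving map $\psi\colon[0,1]^{d-1}\to S^{d-1}$. Let $k_A$ be the map of the cube, given by successive conditional quantiles, that sends Lebesgue measure to the probability measure with density proportional to $(\rho_A\circ\psi)^d$. Put $\Psi_A(w',w_d)=b_A+w_d^{1/d}\rho_A(\zeta)\zeta$, where $\zeta=\psi(k_A(w'))$. All these operations are continuous, and the family of bodies is relatively compact.
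\end{proof}

Let $(\omega,y)$ have the law in the system of models. Independently of this, choose $h$ uniformly in the unit ball of $\RR^d$, and $w$ uniformly in $[0,1]^d$. For $v\in\HH$, let $P_j(v)$ be the pattern generated by the entries of $\omega$ that meet $B(v,j)$. In the chart at $y(v)$, define
\begin{align*}
c(v)&=y(v)\exp h,\\
A_j(v)&=\overline{\operatorname{conv}}\Big(\big(S^v(P_j(v))\cup\{y(v)\}\big)\cap B(c(v),1)\Big),\\
A(v)&=\Big(\frac1\ell\sum_{j=T}^{T+\ell-1}A_j(v)\Big)^{+\theta},\qquad z(v)=\Psi_{A(v)}(w).
\end{align*}
The sum is a Minkowski sum, and the supports are those of $\mathscr S$. The average makes distant constraints on the position take effect gradually.

We note a consequence of the strict convexity of balls. For convex $C$, the set $C^{+o(1)}\cap B(c,1+o(1))$ either has a point that is $\delta$-deep in the ball, or has diameter $O(\sqrt\delta)$. In the first case, its points are approximated by points of $C$ that are deep in the ball. So (G2) shows that, as $i\to\infty$, the body $A_j(v)$ is close to this set for $C=C(P_j(v))$.

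Since $P_j(v)\subset P_{j+k}(v')$ for $k\ge\dist(v,v')$, the sum telescopes. Hence, for $v\in B(p,3W)$, the bodies $A(v)$ and $A(p)$ have Hausdorff distance $O(1/\ell)$, up to an error that vanishes as $i\to\infty$. In particular,
\begin{equation}\label{eq:slow}
\dist(z(v),z(p))=o(\sigma)\qquad\text{for }v\in B(p,3W).
\end{equation}

Call an old pattern \emph{small} if it is generated in $B(p,T-3W)$. If $\omega$ contains a small pattern $D$, then $A(v)$ lies within $o(\sigma)$ of $C(D)^{+\theta}$. If moreover $\omega$ is $L_0$-regular over $D$, then
\begin{equation}\label{eq:body}
A(v)=\big(C(D)\cap B(c(p),1)\big)^{+\theta}\quad\text{up to }o(\sigma),
\end{equation}
whenever the right-hand side is non-empty.

\subsection{Adding noise}
The small variations of $z$ still depend on the model, and we hide them with noise. We arrange that the set of possible outcomes does not depend on these variations.

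Let $\mathcal N\subset\HH$ be an independent $G$-invariant random set that is uniformly discrete and $1$-dense, for instance a random translate of a periodic one. We condition on $\mathcal N$ until the end of the section. For non-empty $J\subset\mathcal N$ of diameter at most $W$, let $p_J$ be its circumcentre, and put $t_J=0.995-0.005/|J|$. A family of positions $(\xi_v)_{v\in J}$ \emph{passes the test of a pattern $D$} if it lies within $t_J\sigma$ of one point of $S^{p_J}(D)^{+\theta}$.

Choose $\xi_v$ uniformly in $B(z(v),\sigma)$, independently for $v\in\mathcal N$. If $v$ belongs to some $J$ such that $(\xi_{v'})_{v'\in J}$ fails the test of $P_T(p_J)$, let $\varphi'(v)$ be a new uniform point of $B(z(v),\sigma/10)$. Otherwise put $\varphi'(v)=\xi_v$. Extend $\varphi'$ to be constant on Voronoi cells. This is a local rule, so it defines a local law on pairs $(\omega,\varphi')$, and also a joint law of $\varphi'$ with each model.

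Fix a ball $B(p,\rho)$ with $\rho\le R_0$, and let $U\subset\mathcal N$ be the finite set of points whose cells meet it. We describe measures on fields on this ball by their densities on $X^U$, and we write $x=\varphi'(p)$.

For a small pattern $D$, define a density $g_D$ as follows. Run the above rule with $z(v)$ equal to a constant $z$ and with the tests of $D$, and integrate the resulting density over $z\in C(D)^{+\theta}$. Define $g$ in the same way, with no constraint on $z$ or on the centre in the tests. By invariance, the distribution of $x$ under $g$ is Haar measure.

\begin{lemma}\label{lem:noise}
The density $g_D$ vanishes unless the field passes all tests of $D$ for $J\subset U$. If it passes them, then $g_D$ lies between two positive constant multiples of $\sigma^{d-d|U|}$.

Condition on $(\omega,y,h)$, where $\omega$ contains $D$. Then the density of $\varphi'$, multiplied by $\vol A(p)$:
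\begin{enumerate}
\item is $O(g_D)$, and vanishes if $\dist(x,A(p))>2\sigma$;
\item equals $(1+o(1))g$ if $x$ is $5\sigma$-deep in $A(p)$;
\item equals $(1+o(1))g_D$ if $\omega$ is $L_0$-regular over $D$ and $\dist(x,c(p))\le1-9\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first make a Euclidean observation. Let $Z$ be closed and convex, let $z\in Z$, and let $t\ge0.99$. Suppose that finitely many points $\xi_v$ lie within $\sigma$ of $z$, and within $t\sigma$ of some point of $Z$. Then some point of $Z$ lies within $t\sigma$ of all the $\xi_v$ and of all points of $B(z,\sigma/10)$.

Indeed, let $z'\in Z$ minimize $\max_v|\xi_v-z'|$, with minimum $t'\sigma$. Strong convexity of the squared distance gives $t'^2\sigma^2+|z-z'|^2\le\sigma^2$. If $|z-z'|\le0.8\sigma$, take $z'$. Otherwise $t'\le0.6$, and the midpoint of $z$ and $z'$ works.

Apply this with $Z=C(D)^{+\theta}$. Since $t_J$ increases strictly with $|J|$, errors $o(\sigma)$ are absorbed. We find that if $(\xi_v)_{v\in J'}$ passes the test of $D$, or if $J'$ is empty, then any extension to $J\supset J'$ by points of the balls $B(z(v),\sigma/10)$ passes it too. The values that are not replaced pass the tests of $P_T$, and hence those of $D$. So the output always passes the tests of $D$, both for the actual rule and for the rule that defines $g_D$.

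Conversely, suppose that a field passes these tests, and let $z'$ be a centre for $J=U$. The set of $z\in Z$ within $\sigma/1000$ of $z'$ has volume of order $\sigma^d$. For such $z$, let $\xi$ agree with the field on $U$ and lie in $B(z,\sigma/10)$ at the other net points within distance $W$ of $U$. Then no value on $U$ is replaced. This gives the lower bound for $g_D$.

Given $z$, the density of the output is $O(\sigma^{-d|U|})$, and it vanishes unless $z(p)$ lies within $2\sigma$ of $x$. As $z(p)$ is uniform on $A(p)$, this gives the upper bound for $g_D$, and also (1).

In case (2), the tests impose no constraint on the centre. In case (3), they are \emph{exactly} the tests of $D$, by regularity, and \eqref{eq:body} shows that $A(p)$ agrees with $C(D)^{+\theta}$ near $x$ up to $o(\sigma)$. Write the density as a sum, over the possible sets of replaced points, of integrals over $z(p)$ and the unobserved $\xi_v$. The indicator of the test results does not involve $z$. By \eqref{eq:slow}, replacing each $z(v)$ by $z(p)$ therefore changes the result by $o(\sigma^{d-d|U|})$. By the lower bound, this is a relative error $o(1)$.
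\end{proof}

The same argument shows that $g_D=O(g)$, and that $g_{D'}=O(g_D)$ for $D\subset D'$. It also shows that $g_{D'}=(1+o(1))g_D$ if $D$ and $D'$ have the same supports near $x$.

\subsection{Elementary patterns}
Partition the unit ball into finitely many cells, with diameters tending to zero as $i\to\infty$. A \emph{new entry} $a$ is a model together with the cell that contains $h$. It records the entries of the configuration of the model that lie within distance $r$ of its site. For elementary patterns $P$, the construction above gives a joint law of $P$ and $\varphi'$. Let $\mu(P)$ be its density, which is a function of the field.

A new entry $a$ determines $c(p)$ and $A(p)$ up to negligible errors. Let $C'(a)=A(p)$, and let $m(a)$ be the total mass of $a$ divided by $\vol A(p)$. For old $D$, keep $m(D)$ and put $C'(D)=C(D)^{+\theta}$.

The \emph{content} of an old entry $a$ is $\gen a$. The content of a new entry is the whole configuration of its model near $p$. For $0\le j\le 2t_*+1$, an entry $a$ is \emph{$j$-good over} an old pattern $D\subset\gen a$ at $(p,x)$ if its content is $(j+1)L_0$-regular over $D$ and, in case $a$ is new,
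\[
\dist(x,c(p))\le1-(10+2j)\theta.
\]
If $a$ is $j$-good at $(p,x)$ and $j \geq 1$, then it is $(j-1)$-good at all $(p',x')$ with $\dist(p,p')\le W$ and $\dist(x,x')\le\theta$. It also remains $j$-good over larger old subpatterns of $\gen a$ generated near $p$.

\begin{lemma}\label{lem:elementary}
Let $D$ be a small pattern with $\dist(x,C(D))\le 3\theta$. Let $a$ run through the entries at one site meeting $B(p,\rho)$ such that $D\subset\gen a$ and $\mu(\gen a)$ is non-zero at some field with position within $\theta$ of $x$.
\begin{enumerate}
\item We have $\mu(D)=(1+o(1))\,m(D)\,g_D$.
\item We have $\mu(\gen a)=O(m(a)g_D)$. If $a$ is $0$-good over $D$, then $\mu(\gen a)=(1+o(1))\,m(a)\,g_D$.
\item The sum of $m(a)$ over those $a$ that are not $j$-good over $D$ is $o(m(D))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the law of $(\omega,y,h)$ on the event that $\omega$ contains $D$ and $y(p)\in B(x,5)$, weighted by $1/\vol A(p)$. This weight is $O(\theta^{-d})$. Since $i$ is chosen last, Lemma \ref{lem:regular} shows that the irregular configurations have weighted mass $o(m(D))$. By (G2) and \eqref{eq:body}, the weighted distribution of $c=c(p)$ on the remaining part is
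\begin{equation}\label{eq:gibbs}
\frac{m(D)}{\vol B(0,1)}\cdot\frac{\vol\big(C(D)\cap B(c,1)\big)}{\vol\big((C(D)\cap B(c,1))^{+\theta}\big)}\;dc,
\end{equation}
up to an error that vanishes weakly, relative to $m(D)$, as $i\to\infty$.

The second fraction is at most one. If $\dist(c,x)\le1-\sqrt\theta$, then by (G2) the set $C(D)\cap B(c,1)$ contains a ball of radius of order $\sqrt\theta$, so the fraction is $1-O(\sqrt\theta)$. The shell $|\dist(c,x)-1|\le\sqrt\theta$ has mass $O(\sqrt\theta\,m(D))$ under \eqref{eq:gibbs}.

Now (1) follows from parts (1) and (3) of Lemma \ref{lem:noise}. For new entries, the same two statements give (2). Claim (3) holds for new entries because an entry that is not good has irregular content or has $c$ in the shell. For old entries, (2) follows from (1) applied to $\gen a$, and (3) is Lemma \ref{lem:regular}.
\end{proof}

Let $P$ be any pattern with maximal entries $a_1,\dots,a_k$, each of which occurs near $x$. Put
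\[
m(P)=\prod_{\emptyset\ne S\subset\{1,\dots,k\}}m\Big(\bigcap_{j\in S}\gen{a_j}\Big)^{(-1)^{|S|+1}}.
\]
The intersections with $|S|\ge2$ are old, they occur, and they are generated in a bounded ball by Lemma \ref{lem:amalg}. Adding an occurring old subpattern to the cover $\{\gen{a_j}\}$ of $P$ changes this product by a factor $1+o(1)$, by (G3) applied inside that subpattern. It follows by inclusion--exclusion that this definition agrees with the old one up to $1+o(1)$, and that the identity in (G3) holds for all such patterns.

\subsection{A marginal problem}
Write $[k]=\{1,\dots,k\}$.

\begin{lemma}\label{lem:marginal}
Let $k\ge2$, and let $\Omega_j^\circ\subset\Omega_j$ be finite sets for $j\in[k]$. For $S\subsetneq[k]$, let $\mu_S$ be measures on $\prod_{j\in S}\Omega_j$ that are compatible under projection. Let $w_j$ be measures on $\Omega_j$, and let $\varepsilon$ be small in terms of $k$. Suppose that
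\[
|w_j(\Omega_j^\circ)-1|\le\varepsilon,\qquad w_j(\Omega_j-\Omega_j^\circ)\le\varepsilon,
\]
and that $\mu_S(a)=(1\pm\varepsilon)\mu_{S-j}(a)w_j(a_j)$ whenever $j\in S$ and $a_j\in\Omega_j^\circ$. Let $\beta$ be a function on $\prod_j(\Omega_j-\Omega_j^\circ)$ with $0\le\beta\le\min_j\mu_{[k]-j}\,w_j$.

Then there is a measure $\mu$ on $\prod_j\Omega_j$ with marginals $\mu_S$, which equals $\beta$ on the domain of $\beta$, and satisfies
\[
\mu(a)=(1+O_k(\varepsilon))\,\mu_{[k]-j}(a)\,w_j(a_j)\qquad\text{whenever }a_j\in\Omega_j^\circ.
\]
\end{lemma}

\begin{proof}
Let $\pi_j$ be the normalized restriction of $w_j$ to $\Omega_j^\circ$, and let $\Sigma_j$ denote summation over the $j$-th coordinate. Extend $\beta$ by zero, and put
\[
\mu=\sum_{S\subsetneq[k]}(-1)^{k-|S|+1}\mu_S\prod_{j\notin S}\pi_j\;+\;\prod_{j=1}^k(1-\pi_j\Sigma_j)\,\beta.
\]
Applying $\Sigma_j$ kills the second summand. In the first, the terms for $S$ and $S\cup\{j\}$ cancel, and only $\mu_{[k]-j}$ remains.

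Given $a$, let $I=\{j:a_j\notin\Omega_j^\circ\}$. If $I=[k]$, then $\mu(a)=\beta(a)$. Otherwise put $b=\mu_I(a)\prod_{j\notin I}\pi_j(a_j)$. Only the sets $S\supset I$ contribute to the first summand. Each contributes $\pm(1+O_k(\varepsilon))b$, and the signs add up to one. The second summand is at most $\varepsilon b$ in absolute value, because $\Sigma_j\beta\le\varepsilon\mu_{[k]-j}$. So $\mu(a)=(1+O_k(\varepsilon))b$, which proves both positivity and the estimate.
\end{proof}

\subsection{General patterns}
Put $\theta_t=10^{-t-1}\theta$. By induction on $t$, we define densities $\mu(P)\ge0$ for all patterns $P$ with a $t$-admissible set of generators. They are defined for fields on any ball $B(p,R_t)$ that meets these generators, compatibly with restriction. For elementary patterns we keep the densities above. We require three properties.
\begin{enumerate}
\item[(I$_t$)] Suppose that $s$ exists in $E$, that $E$ has no entry at $s$, and that $s$ together with generators of $E$ is $t$-admissible. Then $\mu(E)=\sum_a\mu(E\cup\gen a)$, summed over the entries $a$ at $s$ for which $E\cup\gen a$ is a pattern.
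\item[(II$_t$)] Suppose that $E\cup\gen a$ is a pattern, and that $a$ together with generators of $E$ is $t$-admissible. If $a$ is $2t$-good over $D=E\cap\gen a$ at $(p,x)$, then
\[
\mu(E\cup\gen a)=(1+o(1))\,\mu(E)\,m(a)/m(D).
\]
\item[(III$_t$)] There is a convex set $C'(P)$, which is empty or a union of balls of radius $\theta_t$, and a number $\delta_t=O(\sigma)$, with the following properties. We have $\mu(P)=O(m(P)g)$. If $\dist(x,C'(P))>\delta_t$, then $\mu(P)=0$. If $x$ is $\delta_t$-deep in $C'(P)$, then $\mu(P)=(1+o(1))m(P)g$.
\end{enumerate}
When the patterns involved are elementary, (I) holds by construction, and (II) and (III) follow from Lemmas \ref{lem:noise} and \ref{lem:elementary} and from (G3). This includes the case $t=0$.

\medskip\noindent\textbf{Step 1: The definition.}
Let $P$ be non-elementary, with maximal entries $a_1,\dots,a_k$. Let $t$ be its \emph{rank}, that is, the least index for which these entries are $t$-admissible. Put $p=p_P$, and fix a field on $B(p,R_{t-1})$.

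Let $Q_j$ be generated by the entries recorded by $a_j$ that meet this ball, and let $Q=\bigcup Q_j$. If $\mu(Q)$ or some $\mu(\gen{a_j})$ vanishes, put $\mu(P)=0$. Otherwise, let $\Omega_j$ be the set of entries $a$ at the site of $a_j$ that give the same $Q_j$ and have $\mu(\gen a)>0$.

Replace the $a_j$ one at a time and apply Lemma \ref{lem:amalg}(2). This shows that every tuple in $\prod\Omega_j$ generates a pattern with the same maximal sites, and that $\gen{a_j}\cap\gen{a_{j'}}\subset Q_j$ for $j\ne j'$. We define $\mu$ on all these patterns at once.

For $S\subsetneq[k]$, let $P_S$ be generated by $Q$ and the $a_j$ with $j\in S$. This set of generators has smaller type than $\{a_1,\dots,a_k\}$, so it is $(t-1)$-admissible. The measures $\mu_S=\mu(P_S)$ are therefore defined, and they are compatible by (I$_{t-1}$).

Put $w_j(a)=m(a)/m(Q_j)$. Let $\Omega_j^\circ$ consist of the entries that are $(2t-1)$-good over $Q_j$ at $(p,x)$. Then $w_j(\Omega_j-\Omega_j^\circ)=o(1)$ by Lemma \ref{lem:elementary}(3). Since $\sum_{a\in\Omega_j}\mu(\gen a)=\mu(Q_j)>0$, parts (1) and (2) of that lemma give $w_j(\Omega_j^\circ)=1+o(1)$. The remaining hypothesis on the $\mu_S$ in Lemma \ref{lem:marginal} is (II$_{t-1}$).

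Let $C'(P)$ be the union of all balls of radius $\theta_t$ contained in $\bigcap_jC'(P_{[k]-j})$. This set is convex. We define $\mu(P)$ by Lemma \ref{lem:marginal}, with
\[
\beta=\mathbf 1_{C'(P)}(x)\cdot\min_j\mu(P_{[k]-j})\,w_j(a_j).
\]
An idle maximal entry gives a set $\Omega_j$ with one element, so deleting it does not change $\mu(P)$.

\medskip\noindent\textbf{Step 2: Properties (I) and (II).}
Let $E$ and $s$ be as in (I$_t$). Consider the sites of lower level that lie within the recording distance of $s$ and meet $B(p,\kappa(R_t))$. In increasing order of level, adjoin to $E$ an entry at each such site that exists and has none yet, and sum over all choices. Each step is an instance of (I$_{t-1}$).

Fix the result. By Lemma \ref{lem:amalg}(2), every $a$ that records these entries is compatible with $E$, and the maximal sites of $P=E\cup\gen a$ do not depend on $a$. If $P$ is elementary, we are done.

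Otherwise, let $t'\le t$ be the rank of $P$. Our current pattern is generated by entries that $a$ records and by the maximal entries of $P$ other than $a$. So we may use (I$_{t'-1}$) to continue with the sites that meet $B(p_P,R_{t'-1})$. We arrive at the pattern $P_{[k]-j}$ of Step 1, where $a=a_j$. The last summation is then the marginal condition of Lemma \ref{lem:marginal}.

For (II$_t$), follow the same steps with the entries that the given $a$ records. Each of them is good over its intersection with the pattern built so far, because regularity passes to subpatterns. So (II) at a lower index applies to each step. The last step is the estimate in Lemma \ref{lem:marginal}, since $a$ is $(2t-1)$-good at $(p_P,\varphi'(p_P))$. By the identity in (G3), the factors multiply to $(1+o(1))m(a)/m(D)$.

\medskip\noindent\textbf{Step 3: Property (III).}
We use the notation of Step 1. By (G3), we have $m(P_{[k]-j})w_j(a_j)=(1+o(1))m(P)$ for each $j$. This gives the upper bound. If no $a_j$ lies in $\Omega_j^\circ$, then the other two claims follow from the definition of $\beta$.

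Suppose that $a_j\in\Omega_j^\circ$, so that $\mu(P)=(1+o(1))\mu(P_{[k]-j})w_j(a_j)$. As $C'(P)\subset C'(P_{[k]-j})$, the claim about deep points follows. For the claim about the support, it suffices to show that each point of $C'(P_{[k]-j})$ within $\delta_{t-1}$ of $x$ lies within $2\delta_{t-1}$ of $C'(P)$.

Such a point lies in a ball $B(z,\theta_{t-1})\subset C'(P_{[k]-j})$. For fields with position in this ball and for $j'\ne j$, properties (II$_{t-1}$) and (I$_{t-1}$) give
\[
\mu(P_{[k]-j'})=(1+o(1))\,\mu(P_{[k]-\{j,j'\}})\,w_j(a_j)\ \ge\ \tfrac12\,\mu(P_{[k]-j})\,w_j(a_j).
\]
By (III$_{t-1}$), the ball $B(z,\theta_{t-1}-\delta_{t-1})$ therefore lies in $C'(P_{[k]-j'})^{+\delta_{t-1}}$. By convexity, $B(z,\theta_{t-1}-2\delta_{t-1})$ lies in $C'(P_{[k]-j'})$. This holds for all $j'$, and the radius exceeds $\theta_t$. So this ball lies in $C'(P)$, and the induction is complete.

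\begin{proof}[Proof of Proposition \ref{prop:level}]
Give a configuration on a ball of radius at most $R$ the density $\mu$ of the pattern that it generates, and average over $\mathcal N$. By (I), this is a local law, and $\mu(P)$ is the density of the event that the configuration contains $P$. Its marginal on the old entries and the field is the law of $(\omega,\varphi')$. As $\dist(\varphi',y)\le3$, this gives the required coupling and the last assertion of the proposition.

Take $\sqrt{\sigma\theta_{t_*}}$ times the old scale as the new scale. In the new units, $\sigma$ is small and $\theta_{t_*}$ is large. Fields oscillate by $O(\sigma)$, which gives (G1). Property (III) gives (G2), with $\alpha$ depending only on $d$. We have already checked (G3). By (II), an entry that is $(2t_*+1)$-good is clean, so Lemma \ref{lem:elementary}(3) gives (G4).

Thus, for each $R$, we can choose $\theta$, $\sigma$ and $\ell$ so that for all large $i$, the errors in (G1)--(G4) are at most $1/R$ whenever $\kappa(L)\le R$. Now let $R$ tend to infinity sufficiently slowly with $i$.
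\end{proof}

\section{Periodic configurations}\label{sec:periodic}

In this section, we construct models by induction on their dimension.

\subsection{Finite covers}
By \emph{virtually special} we mean virtually compact special. We use two results of Wise.
\begin{enumerate}
\item[(W1)] A hyperbolic group that splits as a finite graph of virtually special groups with quasiconvex edge groups is virtually special \cite[Theorem 13.3]{Wi}.
\item[(W2)] Let $\Pi$ be hyperbolic and virtually special, and let $\Pi_1,\dots,\Pi_k$ be a malnormal family of quasiconvex subgroups. There are finite index subgroups $\dot\Pi_j\subset\Pi_j$ such that, for all finite index normal subgroups $N_j$ of $\Pi_j$ contained in $\dot\Pi_j$, the quotient of $\Pi$ by the normal closure of the $N_j$ is virtually special \cite[Theorem 12.2]{Wi}, \cite{AGM}.
\end{enumerate}
For $\dot\Pi_j$ small enough, $\Pi_j/N_j$ embeds in this quotient \cite[Theorem 1.1]{Os}. Virtually special groups are residually finite. Hence $\Pi$ has a finite index normal subgroup that meets each $\Pi_j$ exactly in $N_j$.

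\subsection{The induction}
We allow the empty tuple of colours, which has one site $s$, with $F_s=\HH$. Consider the following statements.
\begin{enumerate}
\item[(A$_k$)] For every $k$-tuple $\lambda$ and every $r\ge2$, each good sequence extends to a good sequence with the additional level $(\lambda,r)$.
\item[(B$_k$)] Fix a good sequence, a $k$-tuple $\lambda$, and $R\ge3$. For all large $i$, there is a $\Gamma$-invariant positively weighted set of pairs $(s,\omega)$, with finitely many orbits. Here $s$ is a site with colours $\lambda$, and $\omega$ is a configuration on the open $R$-neighbourhood of $F_s$ in which $s$ exists. The stabilizer of $(s,\omega)$ acts properly and cocompactly on $F_s$. For each ball of radius $R/3$ that meets $F_s$, restricting the configurations at $s$ to this ball gives exactly the law of the good sequence on the event that $s$ exists.
\end{enumerate}

\begin{theorem}\label{th:induction}
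Statement $(\mathrm A_k)$ holds for $1\le k\le n$, and statement $(\mathrm B_k)$ holds for $0\le k<n$.
\end{theorem}

This follows by descending induction from the next three lemmas.

\begin{lemma}\label{lem:points}
Statement $(\mathrm A_n)$ holds.
\end{lemma}

\begin{proof}
The subspaces $F_s$ are points. Take $y=\varphi$. Let a model consist of the configuration on a large ball around $F_s$, together with the cell that contains $\varphi(F_s)$ in an equivariant locally finite partition of mesh $o(1)$. There are finitely many orbits of models, by cocompactness. Now apply Proposition \ref{prop:level}.
\end{proof}

\begin{lemma}
For $1\le k<n$, statement $(\mathrm B_k)$ implies $(\mathrm A_k)$.
\end{lemma}

\begin{proof}
Let $\mathscr S$ be good with scale $\eta_i$. View it as a good sequence with a scale $\eta_i'=o(\eta_i)$. Use Lemma \ref{lem:points} to add one level for each $n$-tuple of distinct colours, and call the result $\mathscr S'$. Each added entry determines a position within $O(\eta'_i)$ of the field.

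By Lemma \ref{lem:arr}(1), every $p\in\HH$ lies within distance one of a vertex of the arrangement of present hyperplanes. Take the first added level that has an entry within distance one of $p$. This entry is unique by Lemma \ref{lem:arr}(4). Let $y(p)$ be the position that it determines.

Then $y$ is a local function of the configuration of $\mathscr S'$, and it can be coupled with the field of $\mathscr S$ to within $o(\eta_i)$. Apply (B$_k$) to $\mathscr S'$, with $R$ tending to infinity slowly. The resulting pairs $(s,\omega)$ form a system of models for $\mathscr S$, and Proposition \ref{prop:level} applies.
\end{proof}

\begin{lemma}
For $0\le k<n$, statement $(\mathrm A_{k+1})$ implies $(\mathrm B_k)$.
\end{lemma}

\begin{proof}
We follow the gluing scheme of \cite{Ag}. For each colour $j$ not in $\lambda$, in increasing order, add the level $((\lambda,j),R+3)$. Then fix a large $i$.

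\smallskip\noindent\textbf{Step 1: The gluing equations.}
Let $s$ be an existing site with colours $\lambda$. The present hyperplanes that do not contain $F_s$ cut it into convex \emph{cells} of diameter at most one. The \emph{colour} of a facet of a cell is the least colour of a present vector $e$ for which $F_s\cap H_e$ is the span of that facet. The \emph{label} of the facet is the entry at the site $(s,e)$.

A \emph{decorated cell} consists of $s$, a cell $\Delta$, the old entries at distance less than $R$ from $\Delta$, and the entries at all sites $(s,e)$ that meet $\Delta$. Its present vectors form a finite spanning set. So its stabilizer is trivial, and its mass under the local law is finite. There are finitely many orbits of decorated cells of positive mass, by Lemma \ref{lem:arr}(2), cocompactness, and our finiteness assumptions on entries.

The label $a$ of a facet determines the two adjacent cells, their old entries, and the entries of lower colour that meet the facet. On either side of the facet, the masses of the decorated cells that carry $a$ add up to the mass of $a$. So the masses satisfy a finite system of homogeneous linear equations with integer coefficients: each labelled facet has the same total weight on its two sides.

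The vector of masses is a positive combination of non-negative integer solutions. It therefore suffices to realize a multiple of each such solution by periodic configurations.

\smallskip\noindent\textbf{Step 2: The pieces.}
By descending induction on $j$, we construct compact hyperbolic $(n-k)$-manifolds $M_j$ with convex boundary, whose components have virtually special fundamental groups. The manifold $M_j$ is tiled by decorated cells, with multiplicities proportional to the given solution. Exactly the facets of colour greater than $j$ are interior, and they are glued by elements of $\Gamma$ that match their labels. For the largest colour $j$, take a disjoint union of cells.

The universal cover of a component of $M_j$ develops onto a convex subset of some $F_s$, tiled by decorated cells. The cells around a point are connected through interior facets that contain this point. So they agree on the nearby old entries, and on the entries of colour at most $j$ through the point.

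It follows that each boundary face of colour $j$ of this convex set carries a single label $a$. The face is the closure $\Phi$ of a component of the subspace of $a$ minus the present hyperplanes of lower colour. Thus each face of colour $j$ of $M_j$ is a finite cover of a compact manifold $\operatorname{Stab}_\Gamma(a,\Phi)\backslash\Phi$. By the gluing equations, the total degrees on the two sides of this manifold are equal.

\smallskip\noindent\textbf{Step 3: Gluing.}
The faces of colour $j$ are disjoint and totally geodesic. By compactness, distinct lifts have disjoint limit sets. So in each component of $M_j$, their fundamental groups form a malnormal quasiconvex family.

Choose a sufficiently deep finite index normal subgroup of each group $\operatorname{Stab}_\Gamma(a,\Phi)$. By (W2) and the remark after it, $M_j$ has a finite cover in which every face of colour $j$ is the corresponding regular cover. Taking several copies of the components, we may assume that this cover has constant degree. Each of these regular covers then appears equally often on the two sides, and we glue the copies in pairs.

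The same hyperplanes of lower colour pass through the boundary of a face on both sides. So the result $M_{j-1}$ is a hyperbolic manifold with convex boundary. Its components have hyperbolic fundamental groups, which are virtually special by (W1).

The manifold $M_0$ is closed. Each of its components develops onto some $F_s$, with holonomy in $\Gamma$. The points of $F_s$ at distance less than $R$ from a given old site form an open convex set, so all cells that meet this set agree at that site. We obtain periodic configurations on the $R$-neighbourhood of $F_s$ in which the decorated cells have the required frequencies.
\end{proof}

\section{Non-arithmetic lattices and their trace fields}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{th:main}]
Choose orthogonal positive vectors $e,e'\in K^{n+1}$, and let $\xi$ generate $K$ over $\QQ$. The angle $\vartheta_t$ between $H_e$ and $H_{e+te'}$ satisfies $\tan^2\vartheta_t=t^2q(e')/q(e)$. So the numbers $\cos^2\vartheta_t$ with $t\in\{1,\xi,\xi+1\}$ generate $K$. Add $e$ and these three vectors $e+te'$ to the list $e_1,\dots,e_u$.

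Take $\Gamma$ as in Lemma \ref{lem:arr}. Apply (B$_0$), with $R$ large, to the good sequence of Lemma \ref{lem:start}. We obtain a configuration on $\HH$ in which all $e_j$ are present, and whose stabilizer $\Lambda\subset\Gamma$ acts properly and cocompactly on $\HH$. This proves (1). The present hyperplanes form a locally finite $\Lambda$-invariant family, which gives (2).

Clearly $k(\Lambda)\subset K$. By Borel density and Vinberg's theorem \cite{Vi71}, the Lie algebra $\mathfrak g$ of $G$ has a $\Lambda$-invariant form over $k(\Lambda)$. By (2), the subalgebra $\mathfrak{so}(e_j^\perp)$ is the Lie algebra of the Zariski closure of a subgroup of $\Lambda$. So it is defined over $k(\Lambda)$, and so is its orthogonal complement for the Killing form. These two spaces are the eigenspaces of $\Ad r_j$, where $r_j$ is the reflection in $H_{e_j}$. Hence $\Ad r_j$ is defined over $k(\Lambda)$; compare \cite[Section 2]{EM}.

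If $H_{e_j}$ and $H_{e_{j'}}$ meet at an angle $\vartheta$, then
\[
\tr\Ad(r_jr_{j'})=\binom{n-1}{2}+1+2(n-1)\cos2\vartheta .
\]
Thus $\cos^2\vartheta\in k(\Lambda)$, and so $k(\Lambda)=K$. Since $\Lambda$ is Zariski dense in $\SO(q)$, its ambient group is as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:field}]
Choose $b\in K$ that is positive at the given place and negative at another real place. The form
\begin{equation}\label{eq:form}
q=-bx_0^2+x_1^2+\dots+x_n^2
\end{equation}
is definite at that second place, and hence anisotropic. So Theorem \ref{th:main} applies. The adjoint traces of $\Lambda$ are traces on $\bigwedge^2\OO_K^{n+1}$, so they are integral. Finally, a real number field $K_0$ lies in $K_0(\sqrt l)$, which has at least two real places for any prime $l$ with $\sqrt l\notin K_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:subarithmetic}]
The polynomial $t^5-4t+2$ is irreducible and has exactly three real roots, so its Galois group is $\mathfrak S_5$. Let $K$ be generated by a real root, let $q$ be as in \eqref{eq:form}, and let $\Lambda$ be given by Theorem \ref{th:main}.

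Suppose that $\Lambda$ has a subarithmetic subgroup. Then it has an infinite subgroup $\Lambda_0$ that lies in an arithmetic lattice. The adjoint traces of $\Lambda_0$ generate a totally real subfield of $K$. As $K$ has prime degree and is not totally real, these traces are rational. They are therefore fixed by the embedding of $K$ at which $q$ is definite, and hence bounded. But every non-trivial element of $\Lambda$ is loxodromic, so the adjoint traces of its powers are unbounded. This is a contradiction.
\end{proof}

\end{document}
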